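\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\K{\mathbb K}
\def\F{\mathbb F}

\title{\bf Curves of every genus with Newton slopes bounded away from zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. For every $g\ge p^3$ we construct a curve of genus $g$ over $\F_p$ whose Newton slopes all lie between $1/(4p-3)$ and $1-1/(4p-3)$. If $p-1$ divides $2g$, the slopes can be confined to $[1/p,1-1/p]$, with no restriction on the size of $g$. In particular, in every genus there is a curve over $\F_3$ with all slopes in $[1/3,2/3]$. These results are odd characteristic counterparts of the theorem of van der Geer and van der Vlugt on supersingular curves in characteristic $2$.
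\end{abstract}

\section{Introduction}
Throughout, $p$ is a prime, $\K$ is an algebraic closure of $\F_p$, and a curve is projective, non-singular and geometrically irreducible. Let $\cX$ be a curve of genus $g\ge1$ over a finite subfield $\F_q$ of $\K$, and write
$$|\cX(\F_{q^r})|=q^r+1-(\alpha_1^r+\cdots+\alpha_{2g}^r)\qquad(r\ge1).$$
Fix a valuation $v$ on $\overline{\mathbb Q}$ with $v(p)=1$. The numbers $v(\alpha_i)/v(q)$ are the \emph{Newton slopes} of $\cX$. They do not depend on $q$, they lie in $[0,1]$, and they are symmetric about $1/2$. The smallest one is denoted by $\lambda(\cX)$. Thus $\cX$ has $p$-rank zero exactly when $\lambda(\cX)>0$, and it is supersingular exactly when $\lambda(\cX)=1/2$. We are concerned with
$$\lambda_p(g)=\max\{\lambda(\cX)\mid \cX \text{ is a curve of genus $g$ over }\K\}.$$

Van der Geer and van der Vlugt \cite{GV} proved that $\lambda_2(g)=1/2$ for every $g$. Whether the same holds for odd $p$ is a well-known open question; see \cite{Pr1,Pr2}. It has a positive answer in small genus, see \cite{KHS} for $g=4$. For odd $p$, the method of \cite{GV} only reaches genera built from integers whose digits in base $p$ are $0$ and $1$; see \cite[Sections 2.4--2.5]{Pr1}.

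Much less is known when $p$ is odd and all genera are considered. Faber and van der Geer \cite{FG} showed that curves of $p$-rank zero exist in every genus, whence $\lambda_p(g)\ge 1/g$ for $g\ge2$. Divisibility theorems for exponential sums \cite{MM,MSCK,Bl} give a lower bound of order $1/(p\log_p g)$ for the genera of the curves $y^p-y=f(x)$, with $f$ a polynomial. Li, Mantovan, Pries and Tang \cite{LMPT} realized many unusual Newton polygons in infinite sequences of genera. Kramer-Miller \cite{KM} found curves of genus $g$ whose Newton polygons lie asymptotically above the parabola $y=x^2/4g$. None of these results prevents $\lambda_p(g)$ from tending to zero along some sequence of genera, and we know of no odd prime for which this has been ruled out.

We rule it out for every odd prime, by means of curves defined over the prime field.

\begin{theorem}\label{main}
Let $p$ be odd. For every $g\ge p^3$ there is a curve $\cX$ of genus $g$ over $\F_p$ such that
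\begin{itemize}
\item[\rm(i)] $\lambda(\cX)\ge 1/(4p-3)$;
\item[\rm(ii)] $\lambda(\cX)\ge 1/(2p-1)$ if $g\ge p^{20p}$.
\end{itemize}
\end{theorem}

Under a congruence condition the constant improves, and small genera are covered too.

\begin{theorem}\label{second}
Let $p$ be odd, and let $g\ge1$ be such that $p-1$ divides $2g$. Then there is a curve $\cX$ of genus $g$ over $\F_p$ with $\lambda(\cX)\ge1/p$. In particular, for every $g\ge 1$ some curve of genus $g$ over $\F_3$ has all its slopes in $[1/3,2/3]$.
\end{theorem}

Read for $p=2$, the first assertion of Theorem \ref{second} is the theorem of van der Geer and van der Vlugt. Using that theorem for $p=2$, and \cite{FG} for $g<p^3$, we obtain the following consequence of Theorem \ref{main}.

\begin{corollary}
For every prime $p$ and every $g\ge1$, one has $\lambda_p(g)\ge p^{-3}$.
\end{corollary}

These results do not settle the existence of supersingular curves of every genus in odd characteristic. They prove its weaker form in which $1/2$ is replaced by a positive constant depending only on $p$.

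The use of fibre products of Artin--Schreier curves, with degrees read off from the digits of the genus, comes from \cite{GV}. Two further steps are needed here. First, arbitrary digits are distributed over many equations, so that every exponent has bounded digit sum. Second, the genus of such a fibre product is always divisible by $(p-1)/2$, and we remove this restriction by taking a quotient by $\F_p^*$. The construction is carried out in Section \ref{constr}, the slopes are estimated in Section \ref{prelim}, and the theorems are deduced in Section \ref{proofs}. Section \ref{examples} contains explicit equations.

\section{Tame quotients of elementary abelian covers of the line}\label{constr}
From now on $p$ is odd. Let $s(m)$ be the sum of the digits of an integer $m\ge0$ in base $p$. Then $s(m+m')\le s(m)+s(m')$ and $s(m)\equiv m\pmod{p-1}$.

Let $\mathbf d=(d_0,\dots,d_{n-1})$ be a non-decreasing sequence of positive integers prime to $p$. Let $D$ be the set of its values, and let $m_d$ be the number of times that $d\in D$ occurs. Consider the affine equations
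\begin{equation}\label{eqs}
y_d^{\,p^{m_d}}-y_d=x^d\qquad(d\in D).
\end{equation}
They are defined over $\F_p$. Over $\K$ they define an \'etale cover of the affine $x$-line, which is a torsor under the group $E=\prod_{d\in D}\F_{p^{m_d}}$ of translations of the $y_d$. For $c=(c_d)\in E$, put
$$f_c(x)=\sum_{d\in D}c_dx^d.$$
The next lemma is standard; compare \cite{GS,GV}.

\begin{lemma}\label{genusY}
Equations \eqref{eqs} define a geometrically irreducible affine curve. Its non-singular projective model $\cY_{\mathbf d}$ has exactly one point over $x=\infty$, and
$$2g(\cY_{\mathbf d})=(p-1)\sum_{j=0}^{n-1}p^j(d_j-1).$$
\end{lemma}
\begin{proof}
The trace pairing identifies $E$ with $\mathrm{Hom}(E,\F_p)$. The $\F_p$-torsor attached to $c$ has the coordinate
$$z_c=\sum_{d\in D}\ \sum_{i=0}^{m_d-1}(c_dy_d)^{p^i},$$
and $z_c^p-z_c=f_c(x)$. If $c\ne0$, then $\deg f_c$ is positive and prime to $p$. So this torsor is ramified at infinity, with conductor $\deg f_c+1$. Hence no non-zero character of $E$ vanishes on the inertia group at infinity, and that group is the whole of $E$. This proves the first two assertions.

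As $|E|=p^n$, the Hurwitz and conductor-discriminant formulae give
$$2g(\cY_{\mathbf d})=2-2p^n+\sum_{c\ne0}(\deg f_c+1)=\sum_{c\ne0}(\deg f_c-1).$$
If exactly $j$ terms of $\mathbf d$ are at most $\delta$, then exactly $p^j-1$ non-zero $c$ have $\deg f_c\le\delta$. Therefore the last sum equals $\sum_j(p^{j+1}-p^j)(d_j-1)$.
\end{proof}

The group $\F_p^*$ acts faithfully on $\cY_{\mathbf d}$ by
$$\tau:\ (x,(y_d))\mapsto(\tau x,(\tau^dy_d)).$$
These automorphisms are defined over $\F_p$. Hence so is the quotient curve
$$\cX_{\mathbf d}=\cY_{\mathbf d}/\F_p^*.$$
Quotients by such scalings are familiar from the study of maximal curves; see for instance \cite{GSX}.

\begin{proposition}\label{genusX}
Assume that $d_1,\dots,d_{n-1}$ are prime to $p-1$, and let $e=\gcd(d_0,p-1)$. Then
$$2g(\cX_{\mathbf d})+e-1=\sum_{j=0}^{n-1}p^j(d_j-1).$$
\end{proposition}
\begin{proof}
Let $\tau\ne1$. It fixes the point over $x=\infty$. Its other fixed points have $x=0$, so they are the elements $(y_d)\in E$ with $\tau^dy_d=y_d$ for all $d$. Their number is $p^{\nu(\tau)}$, where $\nu(\tau)$ counts the indices $j$ with $\tau^{d_j}=1$. By our assumption, $\nu(\tau)=1$ for $e-1$ elements $\tau\ne1$, and $\nu(\tau)=0$ for the others. The quotient is tame, so the Hurwitz formula reads
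$$2g(\cY_{\mathbf d})-2=(p-1)(2g(\cX_{\mathbf d})-2)+2(p-2)+(e-1)(p-1).$$
Thus $2g(\cY_{\mathbf d})=(p-1)(2g(\cX_{\mathbf d})+e-1)$, and Lemma \ref{genusY} applies.
\end{proof}

\subsection{Computations with digits}
By Proposition \ref{genusX}, we have to write a given integer as $\sum p^j(d_j-1)$. The digit sums of the $d_j$ are to remain bounded, and the sequence must be non-decreasing. The first lemma does this by cutting an expansion into consecutive blocks.

\begin{lemma}\label{blocks}
Let $R=p^{t_1}+\cdots+p^{t_N}$ with integers $0\le t_1\le\cdots\le t_N$. Let $N=k_0+\cdots+k_{n-1}$ with
$$1\le k_0\le p-1\le k_1\le\cdots\le k_{n-1}.$$
Assume that, among the $t_i$,
\begin{itemize}
\item[\rm(a)] the value $0$ occurs fewer than $k_0$ times;
\item[\rm(b)] each value smaller than $n$ occurs at most $p-1$ times;
\item[\rm(c)] if $n\ge2$, no value occurs more than $k_1$ times.
\end{itemize}
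Then there are positive integers $d_0\le\cdots\le d_{n-1}$, prime to $p$, such that
$$R=\sum_{j=0}^{n-1}p^j(d_j-1),\qquad s(d_j)\le k_j+1,\qquad d_j\equiv k_j+1\pmod{p-1}.$$
\end{lemma}
\begin{proof}
Put $N_{-1}=0$ and $N_j=k_0+\cdots+k_j$. Let $I_j=\{i\mid N_{j-1}<i\le N_j\}$ and
$$d_j=1+\sum_{i\in I_j}p^{t_i-j}.$$
The formula for $R$ is then clear. By (a) and (b), for $0\le j<n$,
\begin{equation}\label{count}
t_i\le j\quad\Longrightarrow\quad i\le k_0-1+j(p-1).
\end{equation}

Let $j\ge1$. Since $N_{j-1}\ge k_0+(j-1)(p-1)$, (\ref{count}) applied to $j-1$ shows that $t_i\ge j$ for every $i\in I_j$. So $d_j$ is an integer. If $i\in I_j$ and $t_i=j$, then (\ref{count}) gives $i\le N_{j-1}+p-2$. Hence at most $p-2$ indices $i\in I_j$ have $t_i=j$. By (a), this also holds for $j=0$. Therefore every $d_j$ is congruent modulo $p$ to one of $1,\dots,p-1$.

As $d_j$ is a sum of $k_j+1$ powers of $p$, both the bound on $s(d_j)$ and the congruence modulo $p-1$ follow.

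Finally, let $j<n-1$. Since $k_{j+1}\ge k_j$, the map $i\mapsto i+k_{j+1}$ sends $I_j$ injectively into $I_{j+1}$. Since $k_{j+1}\ge k_1$, (c) gives
$$t_{i+k_{j+1}}-(j+1)\ge t_i-j.$$
Comparing the sums term by term, we get $d_{j+1}\ge d_j$.
\end{proof}

For the usual expansion of $R$ in base $p$, in which $N=s(R)$, conditions (b) and (c) always hold. Condition (a) then says that the last digit of $R$ is smaller than $k_0$.

\begin{lemma}\label{residues}
Let $m$ be an integer. Put $e=1$ if $m$ is even, and $e=2$ if $m$ is odd. Then $m=a+b$ for some integers $a,b$ with $\gcd(a,p-1)=e$ and $\gcd(b,p-1)=1$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, there is an $a\equiv e\pmod4$ such that $a\not\equiv0,m\pmod\ell$ for every odd prime $\ell$ dividing $p-1$. Then $b=m-a$ is odd, and no such $\ell$ divides $ab$.
\end{proof}

\begin{lemma}\label{shifted}
Every integer $M\ge2p$ has an expansion $M=\sum_{i=0}^hb_ip^{2i}$ with
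$$2p\le b_i<p^2+2p\quad(i<h),\qquad 2p\le b_h<2p^3+2p.$$
\end{lemma}
\begin{proof}
If $M<2p^3+2p$, take $h=0$. Otherwise choose $b_0\equiv M\pmod{p^2}$ with $2p\le b_0<p^2+2p$. The integer $(M-b_0)/p^2$ is larger than $2p-1$ and smaller than $M$, and induction applies to it.
\end{proof}

\subsection{Realization of a prescribed genus}
For a sequence $\mathbf d$ as above, let $s(\mathbf d)=\max_j s(d_j)$. Given $g\ge1$, put
\begin{equation}\label{defR}
e=\begin{cases}1&\text{if }p\nmid 2g+1,\\ 2&\text{if }p\mid 2g+1,\end{cases}
\qquad R=2g+e-1,\qquad
k_0=\begin{cases}p-1&\text{if }e=1,\\ 1&\text{if }e=2.\end{cases}
\end{equation}
In both cases $p\nmid R+1$, the last digit of $R$ is smaller than $k_0$, and
\begin{equation}\label{k0}
\gcd(k_0+1,p-1)=e,\qquad R\equiv k_0+2g\pmod{p-1}.
\end{equation}
By Proposition \ref{genusX}, the curve $\cX_{\mathbf d}$ has genus $g$ provided that
\begin{equation}\label{goal}
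R=\sum_{j=0}^{n-1}p^j(d_j-1),\quad \gcd(d_0,p-1)=e,\quad \gcd(d_j,p-1)=1\ \ (j\ge1).
\end{equation}

\begin{proposition}\label{divisible}
If $p-1$ divides $2g$, then some $\cX_{\mathbf d}$ with $s(\mathbf d)\le p$ has genus $g$.
\end{proposition}
\begin{proof}
By (\ref{k0}), $s(R)\equiv k_0\pmod{p-1}$. As $s(R)\ge1$, we have $s(R)=k_0+(n-1)(p-1)$ for some $n\ge1$. Apply Lemma \ref{blocks} to the usual expansion of $R$, with $k_j=p-1$ for $j\ge1$. The resulting sequence has $s(\mathbf d)\le p$, and it satisfies (\ref{goal}) by (\ref{k0}).
\end{proof}

\begin{proposition}\label{cubic}
If $g\ge p^3$, then some $\cX_{\mathbf d}$ with $s(\mathbf d)\le4p-3$ has genus $g$.
\end{proposition}
\begin{proof}
The integer $R+2$ is even exactly when $e=1$. Write $R+2=a+b$ as in Lemma \ref{residues}. The congruences
$$d_0\equiv a\pmod{p-1},\qquad d_0\equiv R+1\pmod p$$
have two solutions with $0<d_0<2p(p-1)$, both prime to $p$. The two corresponding values of
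$$R_1=(R+1-d_0)/p$$
differ by $p-1$. So we may choose $d_0$ in such a way that $p\nmid R_1+1$. Moreover $R_1+1\equiv b\pmod{p-1}$, whence $R_1+1$ is prime to $p(p-1)$. From $R\ge2p^3$ we obtain $R_1>2p(p-1)>d_0$.

Assume first that $R_1<2p^4$. Take $n=2$ and $d_1=R_1+1$. Then (\ref{goal}) holds. Also $d_0<d_1<2p^4$, and every integer below $2p^4$ has digit sum at most $4p-3$.

Assume now that $R_1\ge2p^4$. Let $B=(p-1)p^2$, and write $R_1=w+BM$ with $B\le w<2B$. Then
$$M>\frac{2p^2}{p-1}-2>2p.$$
Expand $M$ as in Lemma \ref{shifted}, take $n=h+3$, and put
$$d_1=w+1,\qquad d_{i+2}=1+(p-1)p^{i+1}b_i\quad(0\le i\le h).$$
Here $d_1\equiv R_1+1$ and $d_{i+2}\equiv1$ modulo $p(p-1)$, so these integers are prime to $p(p-1)$. Furthermore,
$$\sum_{j=0}^{n-1}p^j(d_j-1)=d_0-1+pw+pB\sum_{i=0}^hb_ip^{2i}=d_0-1+pR_1=R.$$
So (\ref{goal}) holds. The sequence is increasing, since $d_0<B<d_1\le2B<d_2$, and $pb_{i+1}\ge2p^2>b_i$ for $i<h$.

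It remains to bound the digit sums. Both $d_0$ and $d_1$ are smaller than $2p^4$. So is $(p-1)b_i$. Its digit sum is therefore at most $4p-3$, and it is a multiple of $p-1$. Hence it is at most $4(p-1)$, and $s(d_{i+2})\le4p-3$.
\end{proof}

\begin{proposition}\label{large}
If $g\ge p^{20p}$, then some $\cX_{\mathbf d}$ with $s(\mathbf d)\le2p-1$ has genus $g$.
\end{proposition}
\begin{proof}
Lemma \ref{residues} applied to $2g+2$ provides integers $k,k'$ with $p\le k\le k'\le2p-2$, such that $k+1$ and $k'+1$ are prime to $p-1$ and $k+k'\equiv2g\pmod{p-1}$. Put $L=k_0+k+k'$. Then $L\le5(p-1)$, and $L\equiv s(R)\pmod{p-1}$ by (\ref{k0}).

If $s(R)\ge L$, apply Lemma \ref{blocks} to the usual expansion of $R$ with the block sizes
$$k_0,\ p-1,\ \dots,\ p-1,\ k,\ k',$$
where the middle size $p-1$ is repeated $(s(R)-L)/(p-1)$ times.

Otherwise $L-s(R)=r(p-1)$ with $1\le r\le4$. We claim that for some $t\ge7$ the digit of $R$ in position $t$ is non-zero, while those in positions $t-1,\dots,t-4$ vanish. If not, one can descend from the leading digit through non-zero digits, in steps of length at most four, to a position at most $6$. The leading position is then at most $6+4(s(R)-1)<20p$, contrary to $R\ge p^{20p}$.

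In the usual expansion of $R$, replace one term $p^t$ by $p-1$ copies of each of $p^{t-1},\dots,p^{t-r+1}$, together with $p$ copies of $p^{t-r}$. The sum is unchanged, and it now has $s(R)+r(p-1)=L$ terms. No exponent occurs more than $p$ times. The exponents $0,1,2$ are not affected, because $t-r\ge3$. As $k\ge p$, Lemma \ref{blocks} applies with $n=3$ and the block sizes $k_0,k,k'$.

In either case the resulting sequence satisfies (\ref{goal}), and $s(\mathbf d)\le k'+1\le2p-1$.
\end{proof}

\section{Preliminaries to the proofs of the theorems}\label{prelim}
We need the following divisibility property of exponential sums. Estimates in terms of digit sums go back to Moreno and Moreno \cite{MM}; see \cite{MSCK,Bl} for sharper versions. We include a proof, which uses Wilson's method \cite{Wi}.

\begin{lemma}\label{sum}
Let $\zeta$ be a primitive $p$-th root of unity, and let $\sigma\ge1$. Assume that every exponent occurring in $f\in\F_{p^m}[x]$ has digit sum at most $\sigma$. Then
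$$v\Big(\sum_{x\in\F_{p^m}}\zeta^{\mathrm{Tr}(f(x))}\Big)\ge\frac m\sigma,$$
where $\mathrm{Tr}$ is the trace to $\F_p$.
\end{lemma}
\begin{proof}
The function $x^d$ is a product of $s(d)$ maps of the form $x\mapsto x^{p^i}$, each of which is $\F_p$-linear. So, in coordinates over $\F_p$, the function $\mathrm{Tr}(f(x))$ is a polynomial of degree at most $\sigma$ in $m$ variables. Lift it to a polynomial $P$ of degree at most $\sigma$ with non-negative integer coefficients. Our sum equals
$$\sum_{k\ge0}(\zeta-1)^kA_k,\qquad A_k=\sum_{\mathbf x\in\{0,\dots,p-1\}^m}\binom{P(\mathbf x)}k.$$

The polynomial $\binom Pk$ is integer-valued, of degree at most $\sigma k$. Hence it is an integral linear combination of products $\prod_i\binom{x_i}{\kappa_i}$ with $\sum_i\kappa_i\le\sigma k$. The sum of such a product over $\{0,\dots,p-1\}^m$ is $\prod_i\binom p{\kappa_i+1}$. The $i$-th factor is divisible by $p$ unless $\kappa_i=p-1$.

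Put $u=k/(p-1)$. At most $\sigma u$ indices have $\kappa_i=p-1$, and $v(\zeta-1)=1/(p-1)$. Therefore
$$v\big((\zeta-1)^kA_k\big)\ge u+\max(0,m-\sigma u)\ge m/\sigma.\qedhere$$
\end{proof}

\begin{proposition}\label{slopes}
If $\cX_{\mathbf d}$ has positive genus, then $\lambda(\cX_{\mathbf d})\ge1/s(\mathbf d)$.
\end{proposition}
\begin{proof}
The Jacobian of $\cX_{\mathbf d}$ is an isogeny factor of that of $\cY_{\mathbf d}$. So it suffices to bound the slopes of $\cY_{\mathbf d}$. Let $\sigma=s(\mathbf d)$, and choose $\F_q$ containing all the fields $\F_{p^{m_d}}$.

For $z\in\F_{q^r}$, the number of solutions of $y^{p^{m_d}}-y=z$ in $\F_{q^r}$ is the sum of $\zeta^{\mathrm{Tr}(c_dz)}$ over $c_d\in\F_{p^{m_d}}$. This follows from the additive form of Hilbert's Theorem 90. By Lemma \ref{genusY},
$$|\cY_{\mathbf d}(\F_{q^r})|=1+\sum_{c\in E}\ \sum_{x\in\F_{q^r}}\zeta^{\mathrm{Tr}(f_c(x))}.$$
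The term $c=0$ contributes $q^r$. So, by Lemma \ref{sum}, the Frobenius eigenvalues $\beta_i$ of $\cY_{\mathbf d}$ over $\F_q$ satisfy
$$v\Big(\sum_i\beta_i^r\Big)\ge\frac{r\,v(q)}\sigma\qquad(r\ge1).$$
Hence the series
$$\sum_{r\ge1}\Big(\sum_i\beta_i^r\Big)T^r=\sum_i\frac{\beta_iT}{1-\beta_iT}$$
converges $p$-adically in the disc $v(T)>-v(q)/\sigma$. The rational function on the right has a pole at every $1/\beta_i$, so none of these points lies in the disc. Thus $v(\beta_i)\ge v(q)/\sigma$ for all $i$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{second}}\label{proofs}
For Theorem \ref{main}, take $\mathbf d$ from Proposition \ref{cubic} if $p^3\le g<p^{20p}$, and from Proposition \ref{large} if $g\ge p^{20p}$. For Theorem \ref{second}, take $\mathbf d$ from Proposition \ref{divisible}. In each case $\cX_{\mathbf d}$ is a curve of genus $g$ over $\F_p$, and $s(\mathbf d)$ is at most $4p-3$, $2p-1$ and $p$, respectively. Proposition \ref{slopes} gives the stated bounds. \qed

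\medskip
In particular, these curves have $p$-rank zero, and for all $r\ge1$ they satisfy
$$|\cX_{\mathbf d}(\F_{p^r})|\equiv1\pmod{p^{\lceil r/s(\mathbf d)\rceil}}.$$

\section{Examples}\label{examples}
\subsection{The case $p=3$, $g=11$}
Here $e=1$ and $R=22=1+3+9+9$. The blocks are $1+3$ and $9+9$, which give $\mathbf d=(5,7)$. The curve $\cY_{\mathbf d}$ has equations $y_5^3-y_5=x^5$ and $y_7^3-y_7=x^7$. With $U=x^2$, $V=y_5/x$ and $W=y_7/x$, the function field of $\cX_{\mathbf d}$ is $\F_3(U,V,W)$, where
$$UV^3-V=U^2,\qquad UW^3-W=U^3.$$
Its genus is $11$. As $s(5)=s(7)=3$, its slopes lie in $[1/3,2/3]$.

\subsection{The case $p=3$, $g=7$}
Now $e=2$ and $R=15=3+3+9$. The blocks are $3$ and $3+9$, which give $\mathbf d=(4,5)$. The curve $\cY_{\mathbf d}$ has genus $15$, and the involution $\tau=-1$ fixes four of its points. With $U=x^2$, $V=y_4$ and $W=y_5/x$, the quotient has equations
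$$V^3-V=U^2,\qquad UW^3-W=U^2.$$
It has genus $7$, and its slopes lie in $[1/3,2/3]$.

\subsection{A genus not divisible by $(p-1)/2$}
Let $p=13$ and $g=2200$, so that $e=1$ and $R=4400$. In the proof of Proposition \ref{cubic} we may take $a\equiv b\equiv11\pmod{12}$. This leads to $\mathbf d=(59,335)$, and indeed $58+13\cdot334=4400$. The digit sums of $59$ and $335$ in base $13$ are $11$ and $23$. So the quotient by $\F_{13}^*$ of the curve
$$y^{13}-y=x^{59},\qquad z^{13}-z=x^{335}$$
is a curve of genus $2200$ over $\F_{13}$ with all slopes in $[1/23,22/23]$.

\end{document}
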